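\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,bbm,fullpage}

\title{Twisting of graded categories and reconstruction from tube representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\un}{\mathbbm{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
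\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\ind}{\textup{ind-}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\tc}{\tilde{c}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}

\begin{document}

\begin{abstract}
Let $\cC$ be a rigid C$^*$-tensor category graded by a discrete group $\Gamma$.
Twisting $\cC$ by a $3$-cocycle is known to twist its tube algebra by a groupoid $2$-cocycle, and to leave the neutral block of this algebra unchanged.
We extend this to twisting by any $\Gamma$-graded category, and prove the converse.
Every faithful normal braided functor from the representations of the neutral block to the tube representations of another category comes, up to Morita equivalence, from such a twist, and the twisting category is unique up to graded Morita equivalence.
In particular, a braided equivalence of neutral blocks comes from exactly one class in $\rH^3(\Gamma;\T)$.
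No finiteness or amenability is assumed.
For the trivial grading, it follows that the Drinfeld center of the ind-category is a complete Morita invariant, which solves a problem of Neshveyev and Yamashita.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about the \emph{quantum double} of a tensor category is how much of the category it remembers.
For a rigid C$^*$-tensor category $\cC$ with infinitely many simple objects, the appropriate double is the unitary \emph{Drinfeld center} of the ind-category~\cite{NY16}, which we denote by $\cZ(\cC)$.
It is the representation category of Ocneanu's \emph{tube algebra} $\cT(\cC)$~\cite{Ocn,Izu,PSV}, and its tensor product and braiding can also be described in terms of tubes~\cite{DGG,JY}.
Like the category of unitary representations of an infinite group, it is in general neither semisimple nor rigid.

Suppose that $\cC$ is graded by a discrete group $\Gamma$.
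Bhowmick, Ghosh, Rakshit and Yamashita~\cite{BGRY} showed that $\cT(\cC)$ is a Fell bundle over the groupoid $\cG$ of the adjoint action of $\Gamma$.
Their main theorem says that twisting the associator by a $3$-cocycle $\omega$ twists this bundle by a $2$-cocycle $\psi$, so that $\cT(\cC^\omega)\cong\cT(\cC)_\psi$.
They also observed that the \emph{neutral block}, the direct summand of $\cT(\cC)$ over the unit of $\Gamma$, does not change.
Its representations form a braided subcategory $\cZ_e(\cC)\subset\cZ(\cC)$.

Our aim is to find \emph{all} the ways of changing $\cC$ that keep this block.
In place of a cocycle one can use any $\Gamma$-graded category $\cE$, and then
\[
\cC^\cE=\bigoplus_{\gamma\in\Gamma}\cC_\gamma\boxtimes\cE_\gamma,\qquad
\cT(\cC^\cE)\cong\bigoplus_{g\in\cG}\cT(\cC)_g\otimes\cT(\cE)_g .
\]
This formula is elementary, and it gives back the theorem of~\cite{BGRY} when $\cE$ has one simple object in each degree.
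Our main result, Theorem~\ref{thm:main}, is the converse.
If $\cC'$ is any rigid C$^*$-tensor category, every faithful normal braided functor $\cZ_e(\cC)\to\cZ(\cC')$ is induced by a Morita equivalence between $\cC'$ and some $\cC^\cE$, and the functor determines $\cE$ up to graded Morita equivalence.

This gives an intrinsic characterization of cocycle twists (Theorem~\ref{thm:cocycle}).
A graded category $\cC'$ is graded Morita equivalent to some $\cC^\omega$ if and only if $\cZ_e(\cC')$ is braided equivalent to $\cZ_e(\cC)$.
Thus a hypothesis on a single block forces the whole of $\cT(\cC')$ to be strongly Morita equivalent to a $2$-cocycle twist of $\cT(\cC)$.
Moreover the equivalence of blocks determines the class of $\omega$, which $\psi$ may forget completely (Example~\ref{ex:hyp}).

For fusion categories, results of this kind are well known.
Etingof, Nikshych and Ostrik proved that braided equivalences of centers correspond to Morita equivalences~\cite{ENO10,ENO11}.
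The fusion case of Theorem~\ref{thm:cocycle} can be deduced from their work and the theorem of Lan, Kong and Wen on minimal modular extensions~\cite{LKW}.
There are extensions to finite tensor categories~\cite{OU,SY}, including graded ones~\cite{GJS}.
For infinite C$^*$-tensor categories, Neshveyev and Yamashita proved that the center is a Morita invariant~\cite{NY16,NY18a}, and raised the problem of characterizing Morita equivalence by the center~\cite[Introduction]{NY18b}.
To our knowledge this has remained open.
It is settled by the case of trivial $\Gamma$ in our theorem (Corollary~\ref{cor:morita}).
The category $\cC^\cE$ is the familiar fiber product of graded categories, see~\cite{DGPRZ} and the references there.
Zesting, the other generalization of cocycle twisting studied in that paper, changes the neutral block in general and is not treated here.

As in~\cite{ENO11}, we begin by cutting an indecomposable summand out of the image of the canonical commutative algebra of the center.
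In our setting this algebra has no unit and no dual, and the adjoint functors and dimension counts of the finite theory are not available.
We obtain the summand from a spectral projection, as in Ambrose's theory of H$^*$-algebras~\cite{Amb}.
The main observation is that the canonical algebra then coacts on \emph{every} object of the target category.
The category $\cE$ consists of the module functors that preserve this coaction, and an analogue of Fell's absorption principle provides its tensor product.

\smallskip
Section~\ref{sec:prelim} contains conventions and known facts.
In Section~\ref{sec:reg} we study the canonical algebra and its image under a braided functor.
The main results are proved in Section~\ref{sec:main}.
Section~\ref{sec:ex} gives applications, and examples showing the role of the hypotheses.

\section{Preliminaries}\label{sec:prelim}

\subsection{C$^*$-tensor categories and their centers}

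We follow~\cite{NT}.
A \emph{tensor category} will mean an essentially small rigid C$^*$-tensor category with simple unit, closed under finite direct sums and subobjects.
Functors preserve adjoints.
Structure isomorphisms of tensor and module functors, and isomorphisms between tensor functors, are unitary.
We suppress structure isomorphisms and associators, and write $XY$ for $X\otimes Y$.
Standard solutions of the conjugate equations are denoted by $R_X\colon\un\to\bar XX$ and $\bar R_X\colon\un\to X\bar X$.

The category $\ind\cC$ consists of arbitrary orthogonal direct sums of objects of $\cC$.
Its endomorphism algebras are von Neumann algebras, and only the objects of $\cC$ have conjugates in it~\cite[Sections 2.2, 3.1]{NY16}.
Functors defined on $\cC$ are extended to $\ind\cC$ by direct sums.
We write $\cZ(\cC)$ for the category of \emph{ind-objects} $Z$ equipped with natural unitaries
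\[
c^Z_X\colon XZ\to ZX,\qquad c^Z_{XY}=(c^Z_X\otimes1_Y)(1_X\otimes c^Z_Y).
\]
Its tensor product is given by $c^{ZZ'}_X=(1_Z\otimes c^{Z'}_X)(c^Z_X\otimes1_{Z'})$, and its braiding is $c^{Z'}_Z\colon ZZ'\to Z'Z$.
A functor is \emph{normal} if it preserves arbitrary orthogonal direct sums.
Equivalences are normal.

\subsection{Morita equivalence}

A \emph{Morita context} between tensor categories $\cC_1$ and $\cC_2$ is a rigid C$^*$-$2$-category $(\cM_{kl})_{k,l=1,2}$ with $\cM_{12}\ne0$, together with monoidal equivalences $\cM_{kk}\simeq\cC_k$.
We regard it as a monoidal category $\cM=\bigoplus\cM_{kl}$ with unit $\un_1\oplus\un_2$, and define $\cZ(\cM)$ as above.

By a \emph{Q-system} in $\cC$ we mean a unital associative algebra $(Q,m)$ in $\cC$ with $\dim\cC(\un,Q)=1$, $mm^*=1$ and $m^*m=(1\otimes m)(m^*\otimes1)$.
A left $Q$-module is a pair $(N,\lambda\colon QN\to N)$ with
\begin{equation}\label{eq:module}
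\lambda(1\otimes\lambda)=\lambda(m\otimes1),\qquad\lambda\lambda^*=1,\qquad\lambda^*\lambda=(m\otimes1)(1\otimes\lambda^*).
\end{equation}
The $Q$-modules form a Morita context between $\cC$ and the bimodule category ${}_Q\cC_Q$.
Every context is of this form, with $Q=M\bar M$ for a simple $M\in\cM_{12}$; see~\cite{NY18b}.

\begin{thm}[\cite{Sch}, \cite{NY16}, {\cite[Section 4]{NY18a}}]\label{thm:known}
For a Morita context $\cM$, the restriction functors $r_k\colon\cZ(\cM)\to\cZ(\cM_{kk})$ are braided monoidal equivalences.
The tube algebras of $\cM_{11}$ and $\cM_{22}$ are strongly Morita equivalent.
\end{thm}

We say that $r_2r_1^{-1}$ is \emph{induced} by $\cM$.
For the context of $Q$ it is Schauenburg's functor $S_Q(Z)=ZQ$.
Here the right action is $1_Z\otimes m$, the left action is $(1_Z\otimes m)(c^Z_Q\otimes1_Q)$, and the tensor structure comes from the identification $ZQ\otimes_QN=ZN$.

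\subsection{Graded categories and twisting}

From now on $\cC=\bigoplus_{\gamma\in\Gamma}\cC_\gamma$ is a tensor category with a \emph{faithful} grading, that is, $\cC_\gamma\neq0$ for all $\gamma$.
Put $\cD=\cC_e$.
Let $(U_s)_{s\in\cI}$ represent the simple objects of $\cC$, with $U_0=\un$, and write $d_s$ and $R_s$ for $d(U_s)$ and $R_{U_s}$.

The \emph{neutral block} $\cB=\cZ_e(\cC)$ is the full subcategory of $\cZ(\cC)$ consisting of the objects whose underlying ind-object lies in $\ind\cD$.
Their half-braidings are still defined on all of $\cC$.
This is the representation category of the algebra called $\cT_{e,e}$ in~\cite{BGRY}.
Let $F\colon\cB\to\ind\cD$ be the forgetful functor.

\begin{defn}
Let $\cE$ be a tensor category or a Morita context with a $\Gamma$-grading, not necessarily faithful.
The \emph{twist} of $\cC$ by $\cE$ is the monoidal subcategory $\cC^\cE=\bigoplus_\gamma\cC_\gamma\boxtimes\cE_\gamma$ of the Deligne product $\cC\boxtimes\cE$.
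It comes with the faithful normal braided tensor functor
\[
\Phi_\cE\colon\cZ_e(\cC)\to\cZ(\cC^\cE),\qquad\Phi_\cE(Z)=Z\boxtimes\un,\qquad c^{Z\boxtimes\un}_{X\boxtimes E}=c^Z_X\boxtimes1_E .
\]
\end{defn}

Two $\Gamma$-graded tensor categories are \emph{graded Morita equivalent} if they are, with their gradings, the diagonal corners of a $\Gamma$-graded Morita context.

For a normalized $\T$-valued $3$-cocycle $\omega$, let $\Hilb^\omega_\Gamma$ be the category of finite dimensional $\Gamma$-graded Hilbert spaces with associator $\omega$.
The twist by $\cE=\Hilb_\Gamma^\omega$ is the category $\cC^\omega$ of~\cite{BGRY}.
In this case $\Phi_\cE$ identifies $\cZ_e(\cC)$ with $\cZ_e(\cC^\omega)$, because each associator in the definition of the neutral block has an argument of degree $e$.

\subsection{Module functors}

The object $Q_s=U_s\bar U_s$ is a Q-system in $\cD$ with product $d_s^{-1/2}1\otimes R_s^*\otimes1$ and unit $u_s=d_s^{1/2}\bar R_s$.
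It acts on $U_s$ by $\lambda_s=d_s^{-1/2}1\otimes R_s^*$.

Let $\cN$ be a semisimple left $\cD$-module C$^*$-category.
A \emph{balanced} functor $B\colon\cC_\gamma\times\cC_\eta\to\cN$ is a bifunctor that is a left $\cD$-module functor in the first variable, together with natural unitaries $b_V\colon B(XV,Y)\to B(X,VY)$ for $V\in\cD$.
These are required to be multiplicative in $V$ and compatible with the module structure.
The next lemma is standard (cf.~\cite{Ost,ENO10}).
We include a proof to make clear that no finiteness is needed.

\begin{lem}\label{lem:mod}
\leavevmode
\begin{enumerate}
\item If $U_s\in\cC_\gamma$, then $E\mapsto(E(U_s),E(\lambda_s))$ is an equivalence from the category of module functors $\cC_\gamma\to\cN$ to that of left $Q_s$-modules in $\cN$.
\item Composition with $\otimes$ is an equivalence from the category of module functors $\cC_{\gamma\eta}\to\cN$ to that of balanced functors $\cC_\gamma\times\cC_\eta\to\cN$.
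\end{enumerate}
\end{lem}

\begin{proof}
(i) Every $X\in\cC_\gamma$ is a subobject of $(X\bar U_s)U_s$, so it suffices to work with the objects $WU_s$ for $W\in\cD$.
By Frobenius reciprocity, a morphism $WU_s\to W'U_s$ equals $(1\otimes\lambda_s)(f\otimes1)$ for a unique $f\in\cD(W,W'Q_s)$.
Given a module $(N,\lambda)$, put $E(WU_s)=WN$ and send this morphism to $(1\otimes\lambda)(f\otimes1_N)$.
By~\eqref{eq:module}, $\lambda$ is associative and unital, and $\lambda^*=(1\otimes\lambda)(m^*u_s\otimes1)$.
So composites and adjoints are given by formulas in $f$ that do not depend on the module, and $E$ is a module functor.
The same description of morphisms identifies module transformations with $Q_s$-module maps.

(ii) Every object of $\cC_{\gamma\eta}$ is a subobject of some $XY$.
For $f\colon X\to X'V$ and $g\colon VY\to Y'$ put $[f,g]=(1\otimes g)(f\otimes1)$.
As $\bar X'X\in\cD$, Frobenius reciprocity shows that this defines an isomorphism
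\[
\bigoplus_{V\in\Irr(\cD)}\cC(X,X'V)\otimes\cC(VY,Y')\cong\cC(XY,X'Y').
\]
Given $B$, put $E(XY)=B(X,Y)$ and $E([f,g])=B(1,g)\,b_V\,B(f,1)$.
By naturality of $b$, this formula then holds for all $V\in\cD$.
We have
\[
[f',g'][f,g]=[(f'\otimes1)f,\,g'(1\otimes g)],\qquad
[f,g]^*=[(f^*\otimes1)(1\otimes\bar R_V),\,(R_V^*\otimes1)(1\otimes g^*)].
\]
Multiplicativity of $b$ shows that $E$ respects the first formula.
It also gives $b_V^*=B(1,R_V^*\otimes1)\,b_{\bar V}\,B(1\otimes\bar R_V,1)$, so $E$ respects the second.
Finally, a transformation that is natural in $X$ and $Y$ and commutes with $b$ is natural for all $[f,g]$.
\end{proof}

\section{Regular half-braidings and braided functors}\label{sec:reg}

\subsection{Formulas for induced objects}

For $V\in\ind\cD$ put
\[
I(V)=\bigoplus_{s\in\cI}U_sV\bar U_s\in\ind\cD,
\]
and let $\iota_V\colon V\to I(V)$ be the inclusion of the summand $s=0$.
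For $w\colon U_t\to XU_s$ define $\tilde w\colon\bar U_s\to\bar U_tX$ by $(\tilde w\otimes1)R_s=(1\otimes w)R_t$.
The morphisms
\begin{equation}\label{eq:reg}
(d_s/d_t)^{1/2}\sum_ww^*\otimes1_V\otimes\tilde w\colon XU_sV\bar U_s\to U_tV\bar U_tX,
\end{equation}
where $w$ runs through an orthonormal basis of isometries in $\cC(U_t,XU_s)$, form a unitary half-braiding on $I(V)$.
This is proved in~\cite[Section 3.2]{NY16} for $V=\un$, and the factor $1_V$ does not affect the proof; see also~\cite{NY18a}.
We obtain a normal functor $I\colon\ind\cD\to\cB$.
In particular, every object of $\ind\cD$ is a subobject of some $F(Z)$.

Put $L=I(\un)=\bigoplus_sQ_s$ and $\iota=\iota_\un$.
For $V,W\in\ind\cD$ and $Z\in\cB$ define
\begin{align*}
m_{V,W}&=\bigoplus_sd_s^{-1/2}\,1_{U_sV}\otimes R_s^*\otimes1_{W\bar U_s}\colon I(V)I(W)\to I(VW),\\
\kappa_Z&=\bigoplus_s(c^Z_{U_s})^*\otimes1_{\bar U_s}\colon ZL\to I(Z).
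\end{align*}
Here $m_{V,W}$ vanishes on the product of two summands with different indices.
Write $m=m_{\un,\un}$.
The morphism $\kappa_Z$ is unitary, and the following identities are immediate on each summand:
\begin{gather}
m_{VV',W}(m_{V,V'}\otimes1)=m_{V,V'W}(1\otimes m_{V',W}),\qquad m_{V,W}m_{V,W}^*=1,\label{eq:ass}\\
m_{V,V'W}^*m_{VV',W}=(1\otimes m_{V',W})(m_{V,V'}^*\otimes1),\label{eq:frob}\\
m_{V,W}^*\iota_{VW}=\iota_V\otimes\iota_W,\qquad m(1\otimes\iota)=\iota\iota^*,\qquad\kappa_Z(1\otimes\iota)=\iota_Z.\label{eq:iota}
\end{gather}

\begin{lem}
The morphisms $m_{V,W}$ and $\kappa_Z$ belong to $\cB$, and
\begin{gather}
m_{V,\un}\,c^{I(V)}_L=m_{\un,V},\label{eq:comm}\\
m_{Z,Z'}(\kappa_Z\otimes\kappa_{Z'})=\kappa_{ZZ'}(1_{ZZ'}\otimes m)(1_Z\otimes c_L^{Z'}\otimes1_L).\label{eq:kappa}
\end{gather}
\end{lem}

\begin{proof}
For basis elements $w\colon U_t\to XU_s$ and $w'\colon U_t\to XU_{s'}$ we have
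\[
R_t^*(1\otimes w'^*)(\tilde w\otimes1)=\delta_{s,s'}\delta_{w,w'}(d_t/d_s)R_s^* .
\]
Indeed, the left hand side lies in $\cC(\bar U_sU_{s'},\un)$, and for $s=s'$ its composite with $R_s$ is the trace of $w'^*w$.
Hence $(m_{V,W}\otimes1)c_X^{I(V)I(W)}$ and $c_X^{I(VW)}(1\otimes m_{V,W})$ have the same component from $(s,s')$ to $t$, namely
\[
\delta_{s,s'}d_t^{-1/2}\sum_ww^*\otimes1_V\otimes R_s^*\otimes1_W\otimes\tilde w .
\]
The claim for $\kappa_Z$ follows from the naturality relation $(1\otimes w^*)c^Z_{XU_s}=c^Z_{U_t}(w^*\otimes1)$.

Next, a morphism $T\colon I(V)\to Z$ of $\cB$ is determined by $T\iota_V$.
For if $T\iota_V=0$, then $(T\otimes1)c_{U_s}^{I(V)}(1\otimes\iota_V)=0$.
By~\eqref{eq:reg},
\begin{equation}\label{eq:cyc}
c^{I(V)}_{U_s}(1\otimes\iota_V)=d_s^{-1/2}\,1_{U_sV}\otimes R_s,
\end{equation}
so $T$ vanishes on $U_sV\bar U_s$ by Frobenius reciprocity.
By~\eqref{eq:iota} and naturality of half-braidings, the adjoints of both sides of~\eqref{eq:comm} give $\iota\otimes\iota_V$ when composed with $\iota_V$.
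Those of~\eqref{eq:kappa} give $1_Z\otimes\iota\otimes1_{Z'}\otimes\iota$ when composed with $\iota_{ZZ'}$.
\end{proof}

\subsection{Finding a Q-system}

Let $\cC'$ be a tensor category and $\Phi\colon\cB\to\cZ(\cC')$ a braided tensor functor.
Let $G\colon\cB\to\ind\cC'$ be its composite with the forgetful functor, and put
\[
A=G(L),\qquad\mu_{V,W}=G(m_{V,W}),\qquad\mu=G(m).
\]
Since $\Phi$ is braided, $G(c^{I(V)}_L)$ is the half-braiding of $\Phi(I(V))$ evaluated at $A$.
It is therefore natural with respect to every $\eta\colon\un\to A$ in $\ind\cC'$, and~\eqref{eq:comm} gives
\begin{equation}\label{eq:central}
\mu_{\un,V}(\eta\otimes1)=\mu_{V,\un}(1\otimes\eta).
\end{equation}
A \emph{character} for $\Phi$ is a nonzero morphism $\chi\colon A\to\un$ in $\ind\cC'$ with $\chi\mu=\chi\otimes\chi$.

\begin{prop}\label{prop:Q}
If $\Phi$ is faithful, there is a Q-system $Q\in\cC'$, contained in $A$, such that the functor $S_Q\Phi\colon\cB\to\cZ({}_Q\cC'_Q)$ has a character.
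\end{prop}

\begin{proof}
For $X\in\cC'$ and $\xi\colon X\to A$ put $\ell(\xi)=\mu(\xi\otimes1_A)$.
As $\mu\neq0$, we can choose $\xi$ with $\ell(\xi)\neq0$.
Let
\[
\eta=(R_X^*\otimes1_A)\bigl(1_{\bar X}\otimes(\xi^*\otimes1_A)\mu^*\xi\bigr)R_X\colon\un\to A .
\]
By~\eqref{eq:frob}, $h=\ell(\eta)$ equals $y^*y$ for $y=(1_{\bar X}\otimes\ell(\xi))(R_X\otimes1_A)$.
Thus $h$ is positive, and it is nonzero by Frobenius reciprocity.

Associativity and~\eqref{eq:central} give $h\mu=\mu(h\otimes1)=\mu(1\otimes h)$.
The same relations then hold for $f(h)$, for any bounded Borel function $f$.
In particular $\ell(f(h)\eta)=f(h)h$.
Take $f(t)=t^{-1}$ for $t\ge\|h\|/2$ and $f(t)=0$ otherwise, and put $u=f(h)\eta$.
Then $q=\ell(u)$ is a nonzero projection with
\[
q\mu=\mu(q\otimes1)=\mu(1\otimes q),\qquad qu=u .
\]
So the range $Q$ of $q$ is a direct summand of the algebra $A$, with unit $u$.
By~\eqref{eq:frob}, $\mu^*u$ solves the conjugate equations for $Q$.
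Hence $Q$ belongs to $\cC'$.

Again by~\eqref{eq:frob}, the right $Q$-module endomorphisms of $Q$ are closed under adjoints.
They form the finite dimensional C$^*$-algebra $\ell(\cC'(\un,Q))$, and they are bimodule maps by~\eqref{eq:central}.
Replacing $q$ by a minimal projection of this algebra, we get $\dim\cC'(\un,Q)=1$.
Now $Q$ is a Q-system.

Let $\chi\colon AQ\to Q$ be the restriction of $\mu$.
It is nonzero, and it is a right module map by associativity.
It is a left module map because $\mu$ is unchanged by composition with the half-braiding of $\Phi(L)$, by~\eqref{eq:comm}.
Under the identification $AQ\otimes_QAQ=AAQ$, the product of $AQ$ is $\mu\otimes1_Q$, and $\chi\otimes_Q\chi$ is $\chi(1_A\otimes\chi)$.
So $\chi$ is a character by associativity.
\end{proof}

\subsection{Recovering the neutral component}

We say that $\Phi$ \emph{lies over} a tensor functor $\Theta\colon\cD\to\cC'$ if $G\cong\Theta F$ as tensor functors.

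\begin{prop}\label{prop:Theta}
If $\Phi$ is normal and has a character, then it lies over some tensor functor $\Theta\colon\cD\to\cC'$.
\end{prop}

\begin{proof}
Let $p\colon\un\to A$ be the adjoint of a character, so that $\mu^*p=p\otimes p$.
As $\mu^*$ is an isometry, $p^*p=1$ and $\mu(p\otimes p)=p$.
For $V\in\ind\cD$ consider the endomorphism
\[
q_V=\mu_{\un,V}(p\otimes1)=\mu_{V,\un}(1\otimes p)
\]
of $GI(V)$, which is natural in $V$.
From~\eqref{eq:frob} and~\eqref{eq:ass} we get
\begin{equation}\label{eq:q}
\mu_{\un,V}^*q_V=p\otimes q_V,\qquad\mu_{V,W}(q_V\otimes1)=q_{VW}\mu_{V,W}=\mu_{V,W}(1\otimes q_W).
\end{equation}
Applying $p^*\otimes1$ to the first identity gives $q_V^*q_V=q_V$, so $q_V$ is a projection.
For $V=\un$, applying $1\otimes p^*$ instead gives $q_\un=pp^*q_\un=pp^*$.

Let $j_V\colon\Theta(V)\to GI(V)$ be an isometry with range projection $q_V$, where $\Theta(\un)=\un$ and $j_\un=p$.
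This defines a normal functor $\Theta\colon\ind\cD\to\ind\cC'$.
Put
\[
\Theta_2=j_{VW}^*\mu_{V,W}(j_V\otimes j_W)\colon\Theta(V)\Theta(W)\to\Theta(VW).
\]
It is a coisometry by~\eqref{eq:ass} and~\eqref{eq:q}.
It is an isometry because the adjoint of~\eqref{eq:frob} and~\eqref{eq:q} give
\[
\mu_{V,W}^*\mu_{V,W}(j_V\otimes j_W)=(\mu_{V,\un}\otimes1)(j_V\otimes\mu_{\un,W}^*j_W)=(\mu_{V,\un}\otimes1)(j_V\otimes p\otimes j_W)=j_V\otimes j_W .
\]
It is unital, and associative by~\eqref{eq:ass}.
So $\Theta$ is a tensor functor.
It preserves conjugates, and hence maps $\cD$ into $\cC'$.

For $Z\in\cB$, formula~\eqref{eq:kappa} with $Z'=\un$ gives $q_ZG(\kappa_Z)=G(\kappa_Z)(1\otimes pp^*)$.
Therefore
\[
\theta_Z=j_Z^*G(\kappa_Z)(1\otimes p)\colon G(Z)\to\Theta F(Z)
\]
is unitary, and it is natural in $Z$.
Apply $G$ to~\eqref{eq:kappa} and compose with $1\otimes p\otimes1\otimes p$.
Since $G(c_L^{Z'})(p\otimes1)=1\otimes p$ and $\mu(p\otimes p)=p$, we obtain $\Theta_2(\theta_Z\otimes\theta_{Z'})=\theta_{ZZ'}$.
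\end{proof}

\section{Twisting and reconstruction}\label{sec:main}

\subsection{Tube algebra of a twist}

Recall that $\cT(\cC)=\bigoplus_{s,j,k\in\cI}\cC(U_sU_j,U_kU_s)$.
For $f\in\cC(U_sU_k,U_lU_s)$ and $f'\in\cC(U_tU_j,U_kU_t)$, the product and the involution are
\begin{equation}\label{eq:tube}
f\bullet f'=\sum_{r,w}(1\otimes w^*)(f\otimes1)(1\otimes f')(w\otimes1),\qquad
f^\#=(R_s^*\otimes1)(1\otimes f^*\otimes1)(1\otimes\bar R_s),
\end{equation}
where $w$ runs through an orthonormal basis of $\cC(U_r,U_sU_t)$.
Let $\cG$ be the groupoid with arrows $(\sigma,\gamma)\colon\gamma\to\sigma\gamma\sigma^{-1}$ for $\sigma,\gamma\in\Gamma$.
Then $\cT(\cC)$ is a Fell bundle over $\cG$, whose fiber $\cT(\cC)_{(\sigma,\gamma)}$ collects the summands with $U_s\in\cC_\sigma$ and $U_j\in\cC_\gamma$~\cite[Section 4.1]{BGRY}.

\begin{prop}\label{prop:tube}
For a $\Gamma$-graded tensor category $\cE$, the Fell bundle $\cT(\cC^\cE)$ is isomorphic to the fiberwise tensor product
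\[
\cT(\cC)\otimes_\cG\cT(\cE)=\bigoplus_{g\in\cG}\cT(\cC)_g\otimes\cT(\cE)_g .
\]
\end{prop}

\begin{proof}
The simple objects of $\cC^\cE$ are the $U_s\boxtimes E_a$ with simple factors of equal degree.
So the summands of its tube algebra are the spaces $\cC(U_sU_j,U_kU_s)\otimes\cE(E_aE_b,E_cE_a)$.
Such a summand lies over $(\sigma,\gamma)$ when $U_s,E_a$ have degree $\sigma$ and $U_j,E_b$ have degree $\gamma$.
If it is nonzero, $U_k$ and $E_c$ then automatically have the same degree.
This identifies the fibers.
The associators, standard solutions and bases $w$ in~\eqref{eq:tube} can be taken to be tensor products of those of $\cC$ and $\cE$, so both operations are computed factorwise.
\end{proof}

For $\cE=\Hilb^\omega_\Gamma$ the fibers of $\cT(\cE)$ are lines, and the three associators suppressed in $f\bullet f'$ contribute the $2$-cocycle
\[
\psi\bigl((\sigma,\tau\gamma\tau^{-1}),(\tau,\gamma)\bigr)=\omega(\sigma\tau\gamma\tau^{-1}\sigma^{-1},\sigma,\tau)\,\bar\omega(\sigma,\tau\gamma\tau^{-1},\tau)\,\omega(\sigma,\tau,\gamma),
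\]
cf.~\cite{BDGR}.
In this case the proposition is the isomorphism $\cT(\cC^\omega)\cong\cT(\cC)_\psi$ of~\cite{BGRY}.

\subsection{Construction of the twisting category}

In this subsection $\cC'$ is either a tensor category or a Morita context, and $\Phi\colon\cB\to\cZ(\cC')$ is a braided tensor functor lying over $\Theta\colon\cD\to\cC'$.
Transporting the half-braidings, we may assume that $G=\Theta F$.
We regard $\cC'$ as a $\cD$-bimodule category through $\Theta$, and omit $\Theta$ from the notation.

Each $Z\in\cB$ now has two half-braidings: its own $c^Z$ with $\cC$, and the half-braiding $\tc^Z$ of $\Phi(Z)$ with $\cC'$.
Both are multiplicative in $Z$ and natural for morphisms of $\cB$.
Moreover
\begin{equation}\label{eq:agree}
\tc^Z_W=c^Z_W\qquad(W\in\ind\cD).
\end{equation}
This holds for $W=F(Z')$ because $\Phi$ is braided, and passes to subobjects.
Define natural isometries
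\[
\Delta_X=c^L_X(1\otimes\iota)\colon X\to LX\quad(X\in\cC),\qquad
\tilde\Delta_Y=\tc^L_Y(1\otimes\iota)\colon Y\to LY\quad(Y\in\cC').
\]

\begin{defn}
Let $\cE_\gamma$ be the category of left $\cD$-module functors $E\colon\cC_\gamma\to\cC'$ such that
\begin{equation}\label{eq:E}
E(\Delta_X)=\tilde\Delta_{E(X)}\qquad(X\in\cC_\gamma),
\end{equation}
with module transformations as morphisms.
For $s\in\cI$, let $\cC'[s]\subset\cC'$ be the full subcategory of objects $Y$ such that the range of $\tilde\Delta_Y$ lies in $Q_sY$.
\end{defn}

\begin{lem}\label{lem:types}
We have $\cC'=\bigoplus_{s\in\cI}\cC'[s]$.
If $U_s\in\cC_\gamma$, then $E\mapsto E(U_s)$ is an equivalence $\cE_\gamma\to\cC'[s]$.
\end{lem}

\begin{proof}
Since $m$ and $m^*$ are morphisms of $\cB$, the identities~\eqref{eq:iota} give
\begin{gather*}
(m^*\otimes1)\tilde\Delta_Y=\tc^{LL}_Y(1\otimes\iota\otimes\iota)=(1\otimes\tilde\Delta_Y)\tilde\Delta_Y,\\
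(m\otimes1)(1\otimes\tilde\Delta_Y)\tc^L_Y=(m\otimes1)\tc_Y^{LL}(1_{YL}\otimes\iota)=\tc^L_Y(1\otimes\iota\iota^*)=\tilde\Delta_Y\tilde\Delta_Y^*\tc_Y^L .
\end{gather*}
Thus $\lambda=\tilde\Delta_Y^*\colon LY\to Y$ satisfies~\eqref{eq:module}.
The endomorphisms $\epsilon_s=\lambda(u_s\otimes1)$ of $Y$ satisfy $\epsilon_s\epsilon_t=\delta_{s,t}\epsilon_s$, and $\epsilon_s\lambda$ is the part of $\lambda$ supported on $Q_sY$.
If $Y$ is simple they are scalars, so exactly one of them is nonzero, and $Y$ lies in exactly one $\cC'[s]$.
As $\tilde\Delta$ is natural, the first claim follows.
Naturality also shows that $Y\mapsto(Y,\tilde\Delta_Y^*)$ is a fully faithful functor from $\cC'[s]$ to the category of left $Q_s$-modules in $\cC'$.

By~\eqref{eq:agree}, for $W\in\cD$ we have
\[
\Delta_{WX}=(c^L_W\otimes1)(1\otimes\Delta_X),\qquad\tilde\Delta_{WY}=(c^L_W\otimes1)(1\otimes\tilde\Delta_Y).
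\]
Hence a module functor satisfies~\eqref{eq:E} for all $X$ once it does so for $X=U_s$.
By~\eqref{eq:cyc}, $\Delta_{U_s}=\lambda_s^*$.
So the equivalence of Lemma~\ref{lem:mod}(i) carries $\cE_\gamma$ onto the modules $(Y,\tilde\Delta_Y^*)$ with $Y\in\cC'[s]$.
\end{proof}

The condition~\eqref{eq:E} involves only $L$.
By absorption, it controls all objects of $\cB$.

\begin{lem}\label{lem:right}
Every $E\in\cE_\gamma$ has a unique right $\cD$-module structure $\rho_{X,V}\colon E(X)V\to E(XV)$ such that
\begin{equation}\label{eq:rho}
E(c^Z_X)\,\rho_{X,Z}=\tc^Z_{E(X)}\qquad(Z\in\cB).
\end{equation}
It makes $E$ a bimodule functor, and the morphisms of $\cE_\gamma$ are bimodule transformations.
\end{lem}

\begin{proof}
Define unitaries $\rho_{X,Z}$ by~\eqref{eq:rho}, for $X\in\ind\cC_\gamma$ and $Z\in\cB$.
They are natural in $X$, in $E$, and for morphisms of $\cB$.
By~\eqref{eq:agree}, $\rho_{WX,Z}=1_W\otimes\rho_{X,Z}$ for $W\in\ind\cD$.
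Using this and naturality in $X$, we find
\begin{equation}\label{eq:rhomult}
\rho_{X,ZZ'}=E(c_X^Z\otimes1)^*\,\rho_{ZX,Z'}\,(\tc^Z_{E(X)}\otimes1)=\rho_{XZ,Z'}(\rho_{X,Z}\otimes1).
\end{equation}
Condition~\eqref{eq:E} says that $\rho_{X,L}(1\otimes\iota)=E(1_X\otimes\iota)$.
Together with~\eqref{eq:rhomult} it gives
\begin{equation}\label{eq:rhoiota}
\rho_{X,ZL}(1\otimes1_Z\otimes\iota)=E(1_{XZ}\otimes\iota)\,\rho_{X,Z}.
\end{equation}

Now let $f\colon F(Z)\to F(Z')$ be any morphism of $\ind\cD$.
Then $\hat f=\kappa_{Z'}^*I(f)\kappa_Z\colon ZL\to Z'L$ is a morphism of $\cB$, and $\hat f(1\otimes\iota)=f\otimes\iota$ by~\eqref{eq:iota}.
Using~\eqref{eq:rhoiota} twice, we get
\begin{align*}
E(1_{XZ'}\otimes\iota)\,\rho_{X,Z'}(1\otimes f)&=\rho_{X,Z'L}(1\otimes\hat f)(1\otimes1_Z\otimes\iota)\\
&=E(1_X\otimes\hat f)\,\rho_{X,ZL}(1\otimes1_Z\otimes\iota)
=E(1_{XZ'}\otimes\iota)E(1_X\otimes f)\,\rho_{X,Z}.
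\end{align*}
As $\iota$ is an isometry, $\rho$ is natural with respect to $f$.
Every $V\in\ind\cD$ is a subobject of some $F(Z)$, so $\rho$ extends uniquely to natural unitaries $\rho_{X,V}$.
The identities above, and naturality in $E$, pass to subobjects.
\end{proof}

\begin{prop}\label{prop:E}
The category $\cE=\bigoplus_\gamma\cE_\gamma$ is a $\Gamma$-graded tensor category, or a $\Gamma$-graded Morita context if $\cC'$ is a context.
Evaluation $X\boxtimes E\mapsto E(X)$ is a monoidal equivalence $\cC^\cE\to\cC'$.
It restricts to $\Theta$ on $\cD\boxtimes\un$ and carries $\Phi_\cE$ to $\Phi$.
\end{prop}

\begin{proof}
Take $E\in\cE_\gamma$ and $E'\in\cE_\eta$, with right module structures $\rho$ and $\rho'$.
The functor $(X,Y)\mapsto E(X)E'(Y)$ is balanced by $\rho^*\otimes1$.
Lemma~\ref{lem:mod}(ii) provides a module functor $K\colon\cC_{\gamma\eta}\to\cC'$ and natural unitaries $J_{X,Y}\colon E(X)E'(Y)\to K(XY)$ with
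\begin{equation}\label{eq:J}
J_{VX,Y}=1_V\otimes J_{X,Y},\qquad J_{XV,Y}(\rho_{X,V}\otimes1)=J_{X,VY}\qquad(V\in\ind\cD).
\end{equation}
For $Z\in\cB$, formulas~\eqref{eq:rho} and~\eqref{eq:J} give
\begin{align*}
K(c^Z_{XY})J_{X,YZ}(1\otimes\rho'_{Y,Z})&=K(c_X^Z\otimes1)J_{X,ZY}(1\otimes\tc^Z_{E'(Y)})\\
&=J_{ZX,Y}(\tc^Z_{E(X)}\otimes1)(1\otimes\tc^Z_{E'(Y)})=\tc^Z_{K(XY)}(J_{X,Y}\otimes1_Z).
\end{align*}
Taking $Z=L$ and composing with $1\otimes\iota$, we see that $K$ satisfies~\eqref{eq:E} on the objects $XY$.
Hence $K\in\cE_{\gamma\eta}$.
The same identity then shows that the right module structure $\rho^K$ of $K$ satisfies
\begin{equation}\label{eq:Jright}
J_{X,YV}(1\otimes\rho'_{Y,V})=\rho^K_{XY,V}(J_{X,Y}\otimes1_V),
\end{equation}
first for $V=F(Z)$ and then for all $V$.

We put $E\otimes E'=K$.
By Lemmas~\ref{lem:right} and~\ref{lem:mod}(ii), there is a unique tensor product of morphisms for which $J$ is natural in $E$ and $E'$.
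By~\eqref{eq:J} and~\eqref{eq:Jright}, the two unitaries $J(J\otimes1)$ and $J(1\otimes J)$ defined on $E(X)E'(Y)E''(T)$ are module transformations, balanced in both places.
Applying Lemma~\ref{lem:mod}(ii) twice, we obtain a unique unitary
\[
\alpha\colon(E\otimes E')\otimes E''\to E\otimes(E'\otimes E'')\quad\text{with}\quad\alpha_{XYT}\,J(J\otimes1)=J(1\otimes J).
\]
By uniqueness, $\alpha$ is natural.
Both paths in the pentagon intertwine the same two unitaries defined on $E_1(X_1)\cdots E_4(X_4)$, so they agree.
The functor $\Theta$ lies in $\cE_e$ by~\eqref{eq:agree}.
The two module structures of $E$ give unitaries $\Theta\otimes E\cong E\cong E\otimes\Theta$, and the triangle axiom is the second identity in~\eqref{eq:J}.
Thus $\cE$ is a graded monoidal C$^*$-category.
By Lemma~\ref{lem:types} it is semisimple, and its unit has the same endomorphisms as the unit of $\cC'$.

By the definition of $\alpha$, evaluation is a tensor functor with tensor structure $J$.
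By Lemma~\ref{lem:types} it maps $U_s\boxtimes\cE_\gamma$ equivalently onto $\cC'[s]$, so it is an equivalence.
Formula~\eqref{eq:rho} says that it carries the half-braiding of $\Phi_\cE(Z)$ to $\tc^Z$.

It remains to prove rigidity.
Let $E\in\cE_\gamma$ and $U_s\in\cC_\gamma$.
The object $U_s\boxtimes E$ has a conjugate because $\cC^\cE\simeq\cC'$, and $\bar U_s\boxtimes\un$ has one in $\cC\boxtimes\cE$.
Hence so do their product $\bar U_sU_s\boxtimes E$ and its direct summand $\un\boxtimes E$.
If $\bigoplus_tU_t\boxtimes E_t$ is a conjugate of $\un\boxtimes E$, the solutions of the conjugate equations factor through the summand $t=0$.
So $E_0$ is a conjugate of $E$.
If $\cC'$ is a context, then $\cE_{kl}$ consists of the functors with values in $\cC'_{kl}$, and it is nonzero by Lemma~\ref{lem:types}.
\end{proof}

\subsection{Classification of twists}

\begin{thm}\label{thm:main}
Let $\cC$ be a rigid C$^*$-tensor category with simple unit, faithfully graded by a discrete group $\Gamma$.
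\begin{enumerate}
\item Let $\cC'$ be any rigid C$^*$-tensor category with simple unit, and let $\Phi\colon\cZ_e(\cC)\to\cZ(\cC')$ be a faithful normal braided tensor functor.
Then there are a $\Gamma$-graded tensor category $\cE$ and a Morita context between $\cC^\cE$ and $\cC'$ whose induced equivalence carries $\Phi_\cE$ to $\Phi$, up to isomorphism.
In particular, $\cT(\cC')$ is strongly Morita equivalent to $\cT(\cC)\otimes_\cG\cT(\cE)$.
\item Two $\Gamma$-graded tensor categories $\cE^1$ and $\cE^2$ are graded Morita equivalent if and only if there is a braided equivalence $\Psi\colon\cZ(\cC^{\cE^1})\to\cZ(\cC^{\cE^2})$ with $\Psi\Phi_{\cE^1}\cong\Phi_{\cE^2}$ as tensor functors.
\end{enumerate}
\end{thm}

\begin{proof}
(i) By Propositions~\ref{prop:Q} and~\ref{prop:Theta}, there is a Q-system $Q$ such that $S_Q\Phi$ lies over a tensor functor.
Proposition~\ref{prop:E} gives an equivalence $\cC^\cE\simeq{}_Q\cC'_Q$ carrying $\Phi_\cE$ to $S_Q\Phi$.
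The last claim follows from Theorem~\ref{thm:known} and Proposition~\ref{prop:tube}.

Before proving (ii), we record a consequence:
\begin{equation}\label{eq:induced}
\text{every braided equivalence }\cZ(\cC_1)\to\cZ(\cC_2)\text{ is induced by a Morita context.}
\end{equation}
Indeed, apply (i) to $\cC_1$ with the trivial grading.
Then $\Phi_\cE\colon\cZ(\cC_1)\to\cZ(\cC_1\boxtimes\cE)$ is an equivalence.
Every object $\un\boxtimes E$ is contained in an object of the center, hence in some $Z\boxtimes\un$.
So $\un$ is the only simple object of $\cE$.

(ii) Suppose that $\cE$ is a graded context with corners $\cE^k$.
Then $\cC^\cE$ is a context with corners $\cC^{\cE^k}$, and $r_k\Phi_\cE=\Phi_{\cE^k}$.
So we can take $\Psi=r_2r_1^{-1}$.

Conversely, given $\Psi$, choose a context $\cM$ that induces it, by~\eqref{eq:induced}.
The functor $\Phi=r_1^{-1}\Phi_{\cE^1}\colon\cB\to\cZ(\cM)$ satisfies $r_k\Phi\cong\Phi_{\cE^k}$ for $k=1,2$.
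Hence it lies over the functor $\cD\to\cM_{11}\oplus\cM_{22}$ given by $V\mapsto(V\boxtimes\un)\oplus(V\boxtimes\un)$.
Proposition~\ref{prop:E} produces a graded context $\cE$, and it remains to identify its corners.
In $\cM_{kk}=\cC^{\cE^k}$ we have $\tc^Z_{X\boxtimes E}=c^Z_X\boxtimes1_E$.
So for $E\in\cE^k_\gamma$ the functor $X\mapsto X\boxtimes E$ satisfies~\eqref{eq:E}, and its right module structure is the identity.
This defines a graded tensor functor $\cE^k\to\cE_{kk}$.
It is an equivalence by Lemma~\ref{lem:types}, because the objects of $\cM_{kk}$ that lie in $\cM[s]$ are exactly the $U_s\boxtimes E$.
\end{proof}

We can now single out the cocycle twists.
Recall that $\cZ_e(\cC)=\cZ_e(\cC^\omega)$ for every $\omega$.

\begin{thm}\label{thm:cocycle}
Let $\cC$ and $\cC'$ be faithfully graded by $\Gamma$ and $\Gamma'$, and let $\Phi\colon\cZ_e(\cC)\to\cZ_e(\cC')$ be a braided equivalence.
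Then there is exactly one class $[\omega]\in\rH^3(\Gamma;\T)$ such that $\Phi$ extends, up to monoidal isomorphism, to a braided equivalence $\cZ(\cC^\omega)\to\cZ(\cC')$.

Moreover, there is an isomorphism $\Gamma'\cong\Gamma$ under which $\cC'$ is graded Morita equivalent to $\cC^\omega$, and $\cT(\cC')$ is strongly Morita equivalent to $\cT(\cC)_\psi$.
If $\Phi$ lies over a tensor functor $\cC_e\to\cC'_e$, then $\cC'\simeq\cC^\omega$ and $\cT(\cC')\cong\cT(\cC)_\psi$.
\end{thm}

\begin{proof}
The Q-system of Proposition~\ref{prop:Q} lies in $\cC'_e$.
So its context is $\Gamma'$-graded, ${}_Q\cC'_Q$ is faithfully graded, and $S_Q$ restricts to an equivalence of neutral blocks.
If $\Phi$ already lies over a tensor functor, we take $Q=\un$ instead.
By Propositions~\ref{prop:Theta} and~\ref{prop:E} we may therefore assume that $\cC'=\cC^\cE$ and $\Phi=\Phi_\cE$.
We keep the notation $\cC'_e$ for the neutral component of the $\Gamma'$-grading.

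The simple objects contained in objects of $\cZ_e(\cC')$ are those of $\cC'_e$.
The simple objects contained in objects $\Phi_\cE(Z)$ are those of $\cD\boxtimes\un$.
Hence $\cC'_e=\cD\boxtimes\un$.
If $U_s\boxtimes E\in\cC'$ is simple, then $U_s\bar U_s\boxtimes E\bar E$ lies in $\cC_e'$, so $E$ is invertible.
Thus $\cE\simeq\Hilb_\Lambda^\omega$ for a group $\Lambda$ and a normalized $3$-cocycle $\omega$, and its grading is given by a homomorphism $\pi\colon\Lambda\to\Gamma$.

The second factor gives $\cC'$ a faithful $\Lambda$-grading with neutral component $\cC'_e$.
Two simple objects $X,Y$ have the same degree exactly when $X\bar Y$ is neutral.
So the gradings by $\Lambda$ and $\Gamma'$ agree under an isomorphism $\Lambda\cong\Gamma'$.

We claim that $\pi$ is bijective.
A unitary representation $(H,v)$ of a grading group defines an object $H\otimes\un$ of the neutral block, whose half-braiding with objects of degree $\gamma$ is $v(\gamma)$.
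On these objects $\Phi_\cE$ is the pullback along $\pi$.
Since $\Phi_\cE$ is full, the projection of $\ell^2(\Gamma)$ onto $\ell^2(\pi(\Lambda))$ is $\Gamma$-equivariant, so $\pi$ is surjective.
If $E$ is the simple object given by an element of $\ker\pi$, then $\un\boxtimes E$ belongs to $\cC'$, and its half-braiding with every $\Phi_\cE(Z)$ is the identity.
Since $\ell^2(\Lambda)\otimes\un$ is isomorphic to such an object, $\pi$ is injective.

Hence $\cC'\simeq\cC^\omega$.
In view of Theorem~\ref{thm:known} and Proposition~\ref{prop:tube}, only the uniqueness of $[\omega]$ remains.
Suppose that $\Phi$ extends for both $\omega_1$ and $\omega_2$.
By Theorem~\ref{thm:main}(ii), the categories $\Hilb_\Gamma^{\omega_k}$ are the corners of a graded context $\cM$.
Take a simple $M\in\cM_{12}$.
Multiplying it by an invertible object of $\cM_{11}$, we may assume that it has degree $e$.
Then $M\bar M$ and $\bar MM$ are multiples of the units, so $M$ is invertible.
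Thus $X\mapsto\bar MXM$ is a monoidal equivalence that preserves degrees, and $[\omega_1]=[\omega_2]$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Trivial grading}

Recall that the \emph{Brauer--Picard group} of $\cC$ consists of the classes of invertible $\cC$-bimodule categories, that is, of Morita contexts between $\cC$ and itself~\cite{ENO10,NY18b}.

\begin{cor}\label{cor:morita}
Two rigid C$^*$-tensor categories with simple units are Morita equivalent if and only if the Drinfeld centers of their ind-categories are unitarily braided equivalent.
The Brauer--Picard group of $\cC$ is isomorphic to the group of isomorphism classes of unitary braided autoequivalences of $\cZ(\cC)$.
\end{cor}

\begin{proof}
The first claim follows from Theorem~\ref{thm:known} and~\eqref{eq:induced}.
Two composable contexts and their composite lie in a $2$-category with three $0$-cells~\cite[Section 4]{NY18b}, given by Q-systems $\un$, $Q$, $Q'$.
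The central objects $Z\oplus ZQ\oplus ZQ'$ of this $2$-category show that passing to the induced equivalence respects composition.
This map is surjective by~\eqref{eq:induced}.

Suppose that $\cM$ induces the identity.
Then $r_1^{-1}$ lies over the diagonal functor $\cC\to\cM_{11}\oplus\cM_{22}$.
By Proposition~\ref{prop:E}, $\cM\simeq\cC\boxtimes\cE$ compatibly with the identifications of the corners, and each $\cE_{kk}$ has only one simple object.
Then $\cE_{12}$ has only one simple object too, and $\cM_{12}\simeq\cC$ as a bimodule category.
\end{proof}

For a compact quantum group $G$, the category $\cZ(\Rep G)$ consists of the unitary representations of the Drinfeld double of $G$, see~\cite[Section 3]{NY18a}.
So two compact quantum groups are categorically Morita equivalent, in the sense of~\cite{NY18b}, exactly when these representation categories are unitarily braided equivalent.

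\subsection{Torsion-free groups}

A Q-system $M\bar M$ in $\Hilb_\Gamma^\omega$ is supported, with multiplicity one, on the stabilizer of the simple object $M$.
This stabilizer is therefore a finite subgroup of $\Gamma$.
If $\Gamma$ is torsion-free, Corollary~\ref{cor:morita} shows that a tensor category whose center is braided equivalent to $\cZ(\Hilb^\omega_\Gamma)$ is monoidally equivalent to $\Hilb_\Gamma^\omega$.

\begin{expl}\label{ex:hyp}
Let $\Gamma$ be the fundamental group of a closed orientable hyperbolic $3$-manifold.
It is torsion-free, $\rH^3(\Gamma;\T)\cong\T$, and automorphisms of $\Gamma$ act on this circle by $z\mapsto z^{\pm1}$.
The class of $\psi$ is determined by its restrictions to the isotropy groups of $\cG$, which are the centralizers in $\Gamma$.
The restriction at $e$ is identically $1$, and all other centralizers are infinite cyclic.
So $\psi$ is always a coboundary, and $\cT(\cC^\omega)\cong\cT(\cC)$ for every $\Gamma$-graded $\cC$ and every $\omega$.

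On the other hand, by Theorem~\ref{thm:cocycle} the inclusions $\cZ_e(\cC)\subset\cZ(\cC^\omega)$ are pairwise inequivalent as $[\omega]$ runs through the circle.
Even without the inclusions, $\cZ(\Hilb_\Gamma^\omega)$ and $\cZ(\Hilb_\Gamma^{\omega'})$ can be braided equivalent only if $[\omega']=[\omega]^{\pm1}$.
Thus the representation category of a single tube algebra carries a continuum of inequivalent braided tensor structures.
\end{expl}

\subsection{Role of the hypotheses}

\begin{expl}
Faithfulness cannot be dropped from Theorem~\ref{thm:main}.
For $\cC=\Hilb_\Z$, the neutral block is the category of Hilbert spaces with a unitary operator.
Passing to the closed span of the eigenvectors is a normal functor to Hilbert spaces.
It is a braided tensor functor, because the convolution of a nonatomic measure on $\T$ with any measure is nonatomic.
It annihilates $\ell^2(\Z)$, so it does not come from any $\Phi_\cE$.
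\end{expl}

\begin{expl}
Compatibility with the braiding cannot be dropped either.
Let $\omega$ represent a generator of $\rH^3(\Z/3\Z;\T)$.
The categories $\Hilb^\omega_{\Z/3\Z}$ and $\Hilb^{\bar\omega}_{\Z/3\Z}$ are monoidal opposites, so their centers are monoidally equivalent.
Neither has a nontrivial Q-system, since its product would trivialize $\omega$.
They are not equivalent, since inversion acts trivially on $\rH^3(\Z/3\Z;\T)$.
Hence they are not Morita equivalent.
\end{expl}

\end{document}
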